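\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\setenumerate{label={\rm(\alph*)}}
\usepackage[margin=2.8cm]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T^n}
\newcommand{\V}{\mathbb V}
\newcommand{\W}{\mathbb W}
\newcommand{\X}{\mathbb X}
\newcommand{\HH}{\mathbb H}
\newcommand{\A}{\mathscr A}
\newcommand{\B}{\mathscr B}
\newcommand{\D}{\mathscr D}
\newcommand{\CC}{\mathcal C}
\newcommand{\M}{\mathscr M}
\newcommand{\Ln}{\mathscr L^n}
\newcommand{\lebe}{\operatorname{L}}
\newcommand{\sobo}{\operatorname{W}}
\newcommand{\hold}{\operatorname{C}}
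\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\wstar}{\stackrel{*}{\rightharpoonup}}
\newcommand{\mres}{\mathbin{\vrule height 1.6ex depth 0pt width 0.13ex\vrule height 0.13ex depth 0pt width 1.3ex}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\title[Concentration under linear PDE constraints]{Concentration effects under linear PDE constraints\\ have wave cone structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 49J45, Secondary: 35B45, 28B05}
\keywords{Generalized Young measures, Vanishing Mass Conjecture, Wave cone, Higher integrability}

\begin{abstract}
We characterize the concentration effects of measures that asymptotically satisfy a linear PDE of any order with continuous coefficients. This proves the Vanishing Mass Conjecture beyond first order, and the method gives $\lebe^p$ estimates in convex cones that avoid the wave cone.
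\end{abstract}
\maketitle

A bounded sequence in $\lebe^1$ can lose compactness by oscillating or by concentrating, and a generalized Young measure $\nu=(\nu_x,\lambda,\nu_x^\infty)$ records both effects. Kristensen and Rai\c{t}\u{a} \cite{KR} showed that for $\operatorname{BV}$ gradients the oscillation can be removed: if $\nu$ is generated by gradients and $\lambda$ does not charge the boundary, then $(\delta_{\bar\nu_x},\lambda,\nu_x^\infty)$ is generated by gradients too. They extended this to constant rank operators in \cite{KrRa}. These results describe the possible concentrations only through quasiconvex integrands. An explicit description is predicted by Bouchitt\'e's Vanishing Mass Conjecture \cite{Bou}, according to which $\nu_x^\infty$ is a superposition of probability measures with barycentres in the wave cone. Gennaioli and Rindler \cite{GR} recently proved the conjecture for first order operators with constant coefficients, and its converse when the rank is constant and the wave cone is spanning. Their heat flow argument is tied to first order. For higher orders, which include symmetric gradients, only partial results have been available \cite{ARA}. We prove the conjecture and a converse for all orders, with no condition on the rank or on the span.

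Let $\Omega\subset\R^n$, $n\geq2$, be bounded and open with $\Ln(\partial\Omega)=0$, let $\V,\W$ be Euclidean spaces, and for $k\geq1$ and $A_\alpha\in\hold(\overline\Omega,\mathscr L(\V,\W))$ put
$$
\A v=\sum_{|\alpha|\leq k}\partial^\alpha(A_\alpha v),\qquad \A(x,\xi)=\sum_{|\alpha|=k}\xi^\alpha A_\alpha(x),\qquad \Lambda_x=\bigcup_{|\xi|=1}\ker\A(x,\xi).
$$
For $1\leq p<\infty$, $\sobo^{-k,p}(\Omega)$ is the space of sums $\sum_{|\beta|\leq k}\partial^\beta h_\beta$ with $h_\beta\in\lebe^p(\Omega,\W)$, with the quotient norm. For a closed cone $\Lambda\ni0$, let $\CC(\Lambda)$ be the set of superpositions $\int\mu\dif\pi(\mu)$, where $\pi$ is a finite positive measure on the compact set of probability measures $\mu$ on the unit sphere with barycentre $\bar\mu\in\Lambda$.

\begin{theorem}\label{thm}
Let $a\in\lebe^1(\Omega,\V)$, $T\in\sobo^{-k,1}(\Omega)$ and $\lambda\in\M^+(\overline\Omega)$, and let $(\nu_x^\infty)$ be a weakly-* $\lambda$-measurable family of probability measures on the unit sphere of $\V$. Put $v=a\Ln+\bar\nu^\infty\lambda\mres\Omega$ and consider the statements:
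\begin{enumerate}
\item some Young measure $(\nu_x,\lambda,\nu_x^\infty)$ with $\bar\nu_x=a(x)$ is generated by measures $v_j\in\M(\Omega,\V)$ such that $\A v_j\to T$ in $\sobo^{-k,1}(\Omega)$;
\item $(\delta_{a(x)},\lambda,\nu_x^\infty)$ is generated by such a sequence;
\item $\A v=T$ and $\nu_x^\infty\in\CC(\Lambda_x)$ for $\lambda$-a.e.\ $x\in\Omega$.
\end{enumerate}
Then {\rm(a)} and {\rm(b)} are equivalent and imply {\rm(c)}. If $\lambda(\partial\Omega)=0$, all three are equivalent. If $\Omega$ is a $\hold^1$ domain with unit normal $N_x$, then {\rm(a)} holds if and only if {\rm(c)} holds and
\begin{equation}\label{bdry}
\A(x,N_x)\bar\nu_x^\infty=0\quad\text{for $\lambda$-a.e. }x\in\partial\Omega.
\end{equation}
\end{theorem}

Convergence in $\sobo^{-k,1}$ is weaker than the customary convergence in $\sobo^{-k,q}$ with $q>1$, so (c) is necessary in that setting as well. Taking a constant sequence, we recover the theorem of De Philippis and Rindler \cite{DPR} on the singular part of $\A$-free measures. Remark \ref{rem:exact} explains how the theorem of \cite{KR} follows. For gradients, boundary concentrations were characterized in different terms in \cite{BKK}. Further recent work around the first order theory can be found in \cite{ARNV,DGPR} and \cite[Lem.~8.1]{Fill}.

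The inequality behind Theorem \ref{thm} also gives higher integrability. For a measure $v$ and a cone $K$ we write $\dist(v,K)$ for the measure $\dist(\mathrm dv/\mathrm d|v|,K)|v|$.

\begin{theorem}\label{thm:Lp}
Let $K\subset\V$ be a closed convex cone with $K\cap\Lambda_x=\{0\}$ for all $x\in\overline\Omega$. Suppose that $K$ contains no line, or that the $A_\alpha$ with $|\alpha|=k$ are constant. Then there is $p_0>1$ such that, for $1<p<p_0$ and $\omega\Subset\Omega$, each $v\in\M(\Omega,\V)$ with $\dist(v,K)\in\lebe^p(\Omega)$ and $\A v\in\sobo^{-k,p}(\Omega)$ belongs to $\lebe^p(\omega,\V)$, and
$$
\|v\|_{\lebe^p(\omega)}\leq C\bigl(|v|(\Omega)+\|\dist(v,K)\|_{\lebe^p(\Omega)}+\|\A v\|_{\sobo^{-k,p}(\Omega)}\bigr)
$$
with $C$ independent of $v$.
\end{theorem}

Higher integrability was known for cones close to an elliptic subspace \cite{ADHRS}, for special pairs of cones and operators \cite{GRS}, and for first order constant rank operators and cones without lines \cite[Thm.~1.8]{GR}. For general operators of order $k\geq2$, even uniform integrability was known only for narrow cones \cite{ARA}. Measures carried by hyperplanes show that $K$ must avoid the wave cone. The second hypothesis cannot be dropped either, since elliptic equations with continuous coefficients can have $\sobo^{1,1}$ solutions that lie in no $\sobo^{1,p}_{\rm loc}$ with $p>1$ \cite{JMV}. We do not determine the best $p_0$, which depends on both the operator and the cone \cite{GRS}.

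If the rank is not constant, (c) does not suffice for generation by \emph{exact} solutions, see Example \ref{ex}. The oscillation can nevertheless be removed within that class, for a reason unrelated to the equation.

\begin{proposition}\label{prop:exact}
Let $v_j\in\M(\Omega,\V)$, extended by zero, generate $(\nu_x,\lambda,\nu_x^\infty)$ with $\lambda(\partial\Omega)=0$. Then there are $r_j\to0$ and finitely supported probability measures $\sigma_j$ on $B_{r_j}(0)$ such that $(\sigma_j*v_j)$ generates $(\delta_{\bar\nu_x},\lambda,\nu_x^\infty)$ on $\Omega$.
\end{proposition}

Any constant coefficient equation $\A v_j=0$ is inherited by $\sigma_j*v_j$ at distance greater than $r_j$ from $\partial\Omega$.

Our conventions for Young measures are those of \cite{AB,KrRi,KrRa}. We use freely that it suffices to test with integrands that are Lipschitz in the second variable, that diagonal arguments are available for bounded sequences, and that adding a sequence which converges in $\lebe^1$ only translates $\nu_x$. Integrands act on singular parts through their recession integrands. Following \cite{GR}, a \emph{barrier} for a cone $\Lambda$ is a real-valued, convex, positively $1$-homogeneous function that is nonnegative on $\Lambda$.

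The new tool in this paper is a \textbf{nonlocal Kato inequality}. Let $\B$ be a homogeneous operator of any order with constant coefficients, acting on fields with values in a Euclidean space $\X$, with symbol $\B(\xi)$ and wave cone $\Lambda_\B$. On $\T=\R^n/\mathbb Z^n$, take smooth $U$ and $w$ with $\B U=0$, $w>0$ and $w\geq|U|$. Extend them harmonically to $\HH=\T\times(0,\infty)$ by $U_r=P_r*U$ and $w_r=P_r*w$, where $P_r(y)=c_nr(r^2+|y|^2)^{-(n+1)/2}$, and put
$$
\theta=U/w,\qquad f=\log w\qquad\text{on }\HH.
$$
Then $|\theta|\leq1$, and all derivatives decay exponentially as $r\to\infty$. Below, $\nabla$ and $\Delta$ act in all $n+1$ variables. The operator $L=\Delta+2\nabla f\cdot\nabla$ satisfies $\Delta(w\,\cdot)=wL$, $L\theta=0$ and $Lf=|\nabla f|^2$. Hence, for smooth $F$,
\begin{equation}\label{chain}
\frac{\Delta\bigl(wF(f,\theta)\bigr)}{w}=(F_f+F_{ff})|\nabla f|^2+2\sum_i\partial_if\,F_{f\theta}\cdot\partial_i\theta+\sum_iF_{\theta\theta}[\partial_i\theta,\partial_i\theta].
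\end{equation}
The inequality says that, away from the wave cone, the amplitude $w$ can vary only if the direction $\theta$ does. At first order the equation gives pointwise bounds of this kind, as in the subharmonicity theorem of Stein and Weiss \cite{SW}. For higher orders we use instead a Fourier multiplier of the type employed in \cite{DPR}, and the fact that the resulting kernels are dominated by the Poisson kernel. Related ideas appear in the theory of Hardy spaces \cite{Uch} and in the martingale model of \cite{ASW}.

\begin{lemma}\label{kato}
For $0<\kappa\leq1$ let $\Sigma_\kappa\subset\HH$ be the set where $\min_{|\xi|=1}|\B(\xi)\theta|\geq\kappa$. If $b\colon[0,\infty)\to[0,\infty)$ is concave and nondecreasing, then
$$
\int_{\Sigma_\kappa}r\,b(w)\,w|\nabla f|^2\dif x\dif r\leq C\kappa^{-2n-6}\int_\HH r\,b(w)\,w|\nabla\theta|^2\dif x\dif r,\qquad C=C(n,\B).
$$
\end{lemma}

\begin{proof}
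Fix $(x,r)\in\Sigma_\kappa$ and put $z=\theta(x,r)$. The linear forms
$$
m(\xi)y=\frac{\B(\xi)z\cdot\B(\xi)y}{|\B(\xi)z|^2},\qquad\xi\neq0,
$$
are $0$-homogeneous in $\xi$ and satisfy $|\partial^\beta m(\xi)|\leq C\kappa^{-1-|\beta|}|\xi|^{-|\beta|}$. Since $m(\xi)z=1$ and $m(\xi)\widehat U(\xi)=0$, we have $\widehat w=m\,(z\widehat w-\widehat U)$ on $\mathbb Z^n\setminus\{0\}$. Each derivative $\partial_i$ on $\HH$ acts on harmonic extensions by a symbol $s_i(\xi)$, equal to $2\pi\mathrm i\xi_i$ or $-2\pi|\xi|$. Therefore
$$
r\,\partial_iw(\cdot,r)=G_r*(zw_{r/2}-U_{r/2}),\qquad G_r=r^{-n}G(\cdot/r),\qquad\widehat G(\xi)=s_i(\xi)e^{-\pi|\xi|}m(\xi).
$$
For $|\beta|\leq n+2$ we have $|\partial^\beta\widehat G|\leq C\kappa^{-n-3}|\xi|^{1-|\beta|}e^{-|\xi|}$. In a smooth dyadic decomposition, the frequencies $|\xi|\sim2^l$ thus contribute at most $C\kappa^{-n-3}2^{l(n+1)}e^{-2^{l-1}}(1+2^l|y|)^{-n-2}$ to $|G(y)|$. Summing over $l\in\mathbb Z$ gives $|G(y)|\leq C\kappa^{-n-3}(1+|y|)^{-n-1}$, that is, $|G_r|\leq C\kappa^{-n-3}P_{r/2}$. By the Cauchy--Schwarz inequality and $P_{r/2}*w_{r/2}=w_r$,
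\begin{equation}\label{pointwise}
r^2\bigl(w|\nabla f|^2\bigr)(x,r)\leq C\kappa^{-2n-6}\Bigl(P_{r/2}*\frac{|U_{r/2}-zw_{r/2}|^2}{w_{r/2}}\Bigr)(x)=C\kappa^{-2n-6}D_r(x),
\end{equation}
where $D_r=P_{r/2}*Q_{r/2}-Q_r$ and $Q_r=|U_r|^2/w_r$. The equality follows by expanding the square and using $z=U_r(x)/w_r(x)$.

By \eqref{chain}, the bounded function $Q=w|\theta|^2$ satisfies $\Delta Q=q:=2w|\nabla\theta|^2$. Green's formula on $\T\times(r/2,\infty)$ reads
$$
D_r=\frac12\int_{r/2}^\infty\int_{|s-r|}^sP_\tau*q_s\dif\tau\dif s\geq0.
$$
Indeed, for the Fourier mode with $2\pi|\xi|=\mu$, the Dirichlet Green function of $-\partial_s^2+\mu^2$ on $(r/2,\infty)$ with pole at $r$ is $\frac12\int_{|s-r|}^se^{-\mu\tau}\dif\tau$. In this range of integration $s\leq r+\tau\leq3s$, so $P_{r+\tau}\leq3P_s$. By Jensen's inequality and the properties of $b$,
$$
P_\tau*b(w_r)\leq b(w_{r+\tau})\leq b(3w_s)\leq3b(w_s).
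$$
The $\tau$-interval has length at most $r$, and $r\leq2s$. Using the symmetry of $P_\tau$ we obtain
$$
\int_0^\infty\!\!\int_{\T}b(w_r)D_r\dif x\,\frac{\mathrm dr}r\leq\frac32\int_0^\infty\!\!\int_0^{2s}\!\!\int_{\T}b(w_s)q_s\dif x\dif r\dif s=6\int_\HH s\,b(w)\,w|\nabla\theta|^2\dif x\dif s.
$$
Combining this with \eqref{pointwise} finishes the proof.
\end{proof}

We deduce a Jensen inequality with a weight that suppresses bounded values.

\begin{lemma}\label{key}
Let $H$ be a barrier for $\Lambda_\B$ and let $\eps>0$. There is $\eta_0\in(0,\frac12]$ such that, for $0<\eta\leq\eta_0$, $R>0$ and $b(t)=t^\eta/(R^\eta+t^\eta)$, every $U\in\M(\T,\X)$ with $\B U=0$ satisfies
\begin{equation}\label{keyineq}
\int_{\T}b(|U|)\bigl(H(U)+\eps|U|\bigr)\geq b\bigl(|U|(\T)\bigr)\,H\bigl(U(\T)\bigr).
\end{equation}
Here $b(|U|)$ equals $1$ on the singular part of $U$.
\end{lemma}

\begin{proof}
We may assume that $H$ is $1$-Lipschitz and $\eps\leq1$. Mollifications converge area-strictly, and both sides of \eqref{keyineq} are continuous under such convergence \cite{KrRi}. We may therefore take $U$ smooth and use the notation above with $w=(|U|^2+\delta^2)^{1/2}$ on $\T$.

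Let $g=\varrho*H+\frac\eps4(1+|\cdot|^2)$, where $\varrho$ is an even mollifier supported in $B_{\eps/2}(0)$. On the closed unit ball of $\X$,
$$
H+\tfrac\eps4\leq g\leq H+\eps,\qquad g\geq-1,\qquad|g'|\leq2,\qquad g''\geq\tfrac\eps2\,\mathrm{Id}.
$$
By compactness there is $\kappa\in(0,1]$ such that $\dist(\theta,\Lambda_\B)\leq\eps/8$ outside $\Sigma_\kappa$. Consequently $g(\theta)\geq\eps/8$ there.

Write $b$ for $b(w)=b(e^f)$ and let dots denote derivatives in $f$. Then $\dot b=\eta b(1-b)$ and $\ddot b=\eta(1-2b)\dot b$, so
$$
0\leq\dot b\leq\eta b,\qquad\tfrac12\dot b\leq\dot b+\ddot b\leq\tfrac32\dot b.
$$
Apply \eqref{chain} to $\Psi=w\,b(w)g(\theta)$. The last term is at least $\frac\eps2b|\nabla\theta|^2$. If $\eta\leq\eps^2/256$, the modulus of the mixed term is at most
$$
4\dot b|\nabla f||\nabla\theta|\leq\frac\eps4b|\nabla\theta|^2+\frac{16\dot b^2}{\eps b}|\nabla f|^2\leq\frac\eps4b|\nabla\theta|^2+\frac\eps{16}\dot b|\nabla f|^2.
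$$
The quantity $(\dot b+\ddot b)g(\theta)-\frac\eps{16}\dot b$ is nonnegative outside $\Sigma_\kappa$ and is at least $-2\eta b$ everywhere. Hence
$$
\Delta\Psi\geq b(w)\,w\Bigl(\frac\eps4|\nabla\theta|^2-2\eta\,\mathbf 1_{\Sigma_\kappa}|\nabla f|^2\Bigr).
$$
Since $b$ is concave and increasing, Lemma \ref{kato} gives $\int_\HH r\Delta\Psi\geq0$ whenever
\begin{equation}\label{eta}
\eta\leq\eta_0:=\min\bigl\{\eps^2/256,\ \eps\kappa^{2n+6}/(8C)\bigr\}.
\end{equation}
Integrating by parts, this says that $\int_{\T}\Psi(x,0)\dif x\geq\lim_{r\to\infty}\int_{\T}\Psi(x,r)\dif x$. With $\bar U$ and $\bar w$ denoting means over $\T$, we arrive at
$$
\int_{\T}b(w)\bigl(H(U)+\eps w\bigr)\dif x\geq\bar w\,b(\bar w)\,g(\bar U/\bar w)\geq b(\bar w)H(\bar U).
$$
Now let $\delta\to0$.
\end{proof}

The next lemma is not new. Its first part is \cite[Prop.~2.3]{GR}, and its second part is a consequence of \cite{KiKr}. We write $F^\infty(z)=\limsup_{t\to\infty}F(tz)/t$.

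\begin{lemma}\label{dual}
Let $\Lambda\ni0$ be a closed cone and let $\mu$ be a finite positive measure on the unit sphere.
\begin{enumerate}
\item We have $\mu\in\CC(\Lambda)$ if and only if $\langle\mu,H\rangle\geq0$ for all barriers $H$ for $\Lambda$.
\item If $\Lambda=-\Lambda$ is spanning, $\mu\in\CC(\Lambda)$, and $F$ is $\Lambda$-convex of linear growth, then $F(z+\bar\mu)\leq F(z)+\langle\mu,F^\infty\rangle$ for all $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $\CC(\Lambda)$ is a weakly-* closed convex cone, and finite sums $\sum\mu_i$ with $\bar\mu_i\in\Lambda$ are dense in it. Necessity in (a) is Jensen's inequality. If $\mu\notin\CC(\Lambda)$, there is a continuous $h$ on the sphere with $\langle\mu,h\rangle<0\leq\langle\mu',h\rangle$ for all $\mu'\in\CC(\Lambda)$. The function $H(z)=\inf\{\langle\mu',h\rangle:\mu'\geq0,\ \bar\mu'=z\}$ is sublinear and nonnegative on $\Lambda$, and $-h(-z)\leq H(z)\leq h(z)$ for $|z|=1$. So it is a barrier with $\langle\mu,H\rangle<0$.

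In (b), $F$ is Lipschitz, $F^\infty$ is Lipschitz, $\Lambda$-convex and positively $1$-homogeneous, and $F(z+y)\leq F(z)+F^\infty(y)$ for $y\in\Lambda$. By the main theorem of \cite{KiKr}, such an $F^\infty$ has a subgradient at each point of $\Lambda$. Thus $F^\infty(\bar\mu_i)\leq\langle\mu_i,F^\infty\rangle$ when $\bar\mu_i\in\Lambda$. The claim follows for finite sums by iteration, and in general by density.
\end{proof}

We will combine (b) with the following result \cite[Thm.~1.1]{KrRa}, see also \cite{AR}. Let $\B$ have constant rank and spanning wave cone, and let $\nu$ be a Young measure with $\lambda(\partial\Omega)=0$ and $\B$-free barycentre $v$. Write $\lambda^a$ for the Lebesgue density of $\lambda$, and suppose that for a.e.\ $x$
\begin{equation}\label{jensen}
F(\bar\nu_x+\lambda^a(x)\bar\nu_x^\infty)\leq\langle\nu_x,F\rangle+\lambda^a(x)\langle\nu_x^\infty,F^\infty\rangle
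\end{equation}
for all $\B$-quasiconvex $F$ of linear growth. Then $\nu$ is generated by $\phi_j*v+\psi_j$, where the $\phi_j$ are mollifiers and the $\psi_j$ are $\B$-free fields obtained by applying a potential operator to maps in $\hold_c^\infty(\Omega)$. Recall also that $\B$-quasiconvex integrands are $\Lambda_\B$-convex \cite{FM}.

To handle a general $\A$ we lift it to a fixed operator. Let $\X$ be the space of pairs $(z,y)$ with $z\in\V$ and $y=(y_\alpha)_{|\alpha|=k}$, $y_\alpha\in\W$, and put
$$
\D(z,y)=\sum_{|\alpha|=k}\partial^\alpha y_\alpha,\qquad J(x)z=\bigl(z,(A_\alpha(x)z)_{|\alpha|=k}\bigr).
$$
Then $\D(Jv)$ is the principal part of $\A v$, and $J(x)z\in\Lambda_\D$ if and only if $z\in\Lambda_x$. The symbol of $\D$ is surjective for $\xi\neq0$, so $\D$ has constant rank. Its wave cone is spanning because, for $n\geq2$, each monomial $\xi^\alpha$ vanishes at some $\xi\neq0$.

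Lower order terms are harmless. If $\Gamma$ is the Newtonian kernel, then $\sigma=\operatorname{div}(\nabla\Gamma*\sigma)$ and $\nabla\Gamma\in\lebe^1_{\rm loc}$. Hence measures belong to $\sobo^{-1,1}(\Omega)$, and
\begin{equation}\label{lot}
\sigma_j\wstar\sigma\text{ in }\M(\overline\Omega,\W)\quad\Longrightarrow\quad\partial^\beta\sigma_j\to\partial^\beta\sigma\text{ in }\sobo^{-k,1}(\Omega)\quad\text{for }|\beta|<k.
\end{equation}

\begin{lemma}\label{local}
Let $\varphi\in\hold_c^\infty(\Omega)$ be supported in a ball of radius less than $\frac12$, viewed as a subset of $\T$. Let $v\in\M(\Omega,\V)$ satisfy $\A v=\sum_{|\beta|\leq k}\partial^\beta h_\beta$ with $h\in\lebe^p(\Omega)$, $1\leq p<\frac n{n-1}$. Then there is $e\in\lebe^p(\T,\X)$, with zero first component, such that
$$
\D(\varphi Jv-e)=0\ \text{ on }\T,\qquad\|e\|_{\lebe^p}\leq C\bigl(|v|(\Omega)+\|h\|_{\lebe^p}\bigr).
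$$
If $v_j$ converges weakly-* and $h_j$ converges in $\lebe^1$, the corresponding $e_j$ converge in $\lebe^1$.
\end{lemma}

\begin{proof}
By the Leibniz rule, $\D(\varphi Jv)=\sum_{|\alpha|=k}\partial^\alpha(\varphi h_\alpha)+\sum_{|\beta|<k}\partial^\beta\sigma_\beta$, where each $\sigma_\beta$ is a linear combination of $v$ and $h$ with compactly supported continuous coefficients. Testing with constants shows that $\sigma_0$ has mean zero. The periodic Green function $\Gamma$ satisfies $\sigma-\bar\sigma=\operatorname{div}(\nabla\Gamma*\sigma)$ and $\nabla\Gamma\in\lebe^p(\T)$. Iterating this identity, we get $\partial^\beta\sigma_\beta=\sum_{|\alpha|=k}\partial^\alpha(\Gamma_{\alpha\beta}*\sigma_\beta)$ with fixed kernels $\Gamma_{\alpha\beta}\in\lebe^p(\T)$. Take $e=(0,(\varphi h_\alpha+\sum_\beta\Gamma_{\alpha\beta}*\sigma_\beta)_\alpha)$. The last assertion holds because convolution with an integrable kernel turns weak-* convergence into $\lebe^1$ convergence.
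\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
\emph{{\rm(a)} implies {\rm(c)}.} Since $v_j\wstar v$ in $\Omega$, we have $\A v=T$. Take $\varphi\geq0$ as in Lemma \ref{local}. The $\D$-free measures $U_j=\varphi Jv_j-e_j$ have mass at most some $M$, and $e_j\to e$ in $\lebe^1$. Let $\widetilde H$ be a barrier for $\Lambda_\D$, let $\eps>0$, and let $\Phi_R=b(|\cdot|)(\widetilde H+\eps|\cdot|)$ with $b$ as in Lemma \ref{key} and $\eta=\eta_0$. Passing to the limit in \eqref{keyineq} gives
$$
\int_{\T}\bigl\langle\nu_x,\Phi_R(\varphi(x)J(x)\,\cdot-e(x))\bigr\rangle\dif x+\int_\Omega\varphi\,\bigl\langle\nu_x^\infty,(\widetilde H+\eps|\cdot|)\circ J(x)\bigr\rangle\dif\lambda\geq-CMb(M).
$$
As $R\to\infty$, the right hand side tends to zero, and so does the first integral by dominated convergence. We then let $\eps\to0$. Since $\varphi$ is arbitrary and the set of barriers is separable, for $\lambda$-a.e.\ $x\in\Omega$ we have
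\begin{equation}\label{lifted}
\langle\nu_x^\infty,\widetilde H\circ J(x)\rangle\geq0\quad\text{for all barriers $\widetilde H$ for }\Lambda_\D.
\end{equation}
Fix such an $x$, a barrier $H$ for $\Lambda_x$ and $\eps>0$. For large $t$, the function
$$
\widetilde H(z,y)=H(z)+\eps|z|+t|(z,y)-J(x)z|
$$
is a barrier for $\Lambda_\D$. Otherwise, letting $t\to\infty$, we would find a unit vector $J(x)z\in\Lambda_\D$ with $H(z)+\eps|z|\leq0$, which is impossible as $0\neq z\in\Lambda_x$. Thus \eqref{lifted} gives $\langle\nu_x^\infty,H\rangle\geq-\eps$, and (c) follows from Lemma \ref{dual}(a).

\emph{{\rm(a)} implies \eqref{bdry} in $\hold^1$ domains.} Let $\psi\in\hold(\partial\Omega,\W)$. As $N_x\cdot(y-x)=o(|y-x|)$ uniformly for $x,y\in\partial\Omega$, Whitney's extension theorem \cite{Whi} provides $\phi\in\hold^k(\R^n,\W)$ such that, on $\partial\Omega$, $\partial^\beta\phi=0$ for $|\beta|<k$ and $\partial^\alpha\phi=N^\alpha\psi$ for $|\alpha|=k$. Write $\A(v_j-v)=\sum\partial^\beta h_{j,\beta}$ with $h_j\to0$ in $\lebe^1$. We have $|D^l\phi|\leq C\dist(\cdot,\partial\Omega)^{k-l}$ in $\Omega$ for $l\leq k$, so the standard cut-offs of $\phi$ near $\partial\Omega$ are bounded in $\hold^k$. By dominated convergence we may therefore test the equation with $\phi$:
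$$
\int_\Omega\A^*\phi\cdot\mathrm d(v_j-v)=\sum_{|\beta|\leq k}(-1)^{|\beta|}\int_\Omega\partial^\beta\phi\cdot h_{j,\beta}\dif x\to0,
$$
where $\A^*\phi=\sum(-1)^{|\alpha|}A_\alpha^{\mathsf T}\partial^\alpha\phi\in\hold(\overline\Omega,\V)$. The left hand side converges to $(-1)^k\int_{\partial\Omega}\psi\cdot\A(x,N_x)\bar\nu_x^\infty\dif\lambda$, which proves \eqref{bdry}.

\emph{Sufficiency.} Assume (c), and either that $\lambda(\partial\Omega)=0$ or that $\Omega$ is $\hold^1$ and \eqref{bdry} holds. Define measures $\pi_x$ on the unit sphere $\mathbb S$ of $\X$ by $\langle\pi_x,h\rangle=\langle\nu_x^\infty,h\circ J(x)\rangle$ for continuous, positively $1$-homogeneous $h$. Put $\Pi=\int\delta_x\otimes\pi_x\dif\lambda(x)$ and $\bar\Pi=\bar\pi\lambda\mres\Omega$. By Lemma \ref{dual}(a), $\pi_x\in\CC(\Lambda_\D)$ for $\lambda$-a.e.\ $x\in\overline\Omega$. Moreover, $\D\bar\Pi\in\sobo^{-k,1}(\Omega)$, since it differs from $T-\A a$ by lower order terms.

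Call a pair $(\Pi',T')\in\M^+(\overline\Omega\times\mathbb S)\times\sobo^{-k,1}(\Omega)$ \emph{attainable} if there are $U_j\in\lebe^1(\Omega,\X)$ with $\D U_j\to T'$ that generate the Young measure with oscillation $\delta_0$ and concentration $\Pi'$. By diagonalization, attainability is preserved when $\Pi'$ converges weakly-* and $T'$ converges in norm. We claim that $(\Pi,\D\bar\Pi)$ is attainable.

First let $\Pi'=\int_\Omega\delta_x\otimes\pi'_x\dif x$ with $\pi_x'\in\CC(\Lambda_\D)$, and let us show that $(\Pi',\D\bar\pi')$ is attainable. Averaging $\pi'_x$ over small dyadic cubes contained in $\Omega$ preserves membership of $\CC(\Lambda_\D)$ and approximates $\bar\pi'$ in $\lebe^1$. So we may assume that $\pi'_x$ is constant on each of finitely many cubes and zero elsewhere. On each cube, Lemma \ref{dual}(b) verifies \eqref{jensen} for $\B=\D$ and oscillation $\delta_0$. The result quoted from \cite{KrRa} yields $\D$-free fields $\psi_j$, compactly supported in the cubes, such that $U_j=\bar\pi'+\psi_j$ has the required properties.

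It remains to approximate $\Pi$ weakly-* by such $\Pi'$ in such a way that $\D\bar\pi'\to\D\bar\Pi$ in $\sobo^{-k,1}(\Omega)$. These approximations can be added, so we treat $\Omega$ and $\partial\Omega$ separately.

For the interior part, let $(\zeta_i)\subset\hold_c^\infty(\Omega)$ be a locally finite partition of unity. By the Leibniz rule, $\D(\zeta_i\bar\Pi)$ is a sum of derivatives of order at most $k$ of integrable functions with compact support in $\Omega$. Given $\delta>0$, we can thus choose mollifiers $\phi_i$ of radius at most $\delta$ such that the mollified $\zeta_i$ still form a locally finite family in $\hold_c^\infty(\Omega)$ and
$$
\|\D(\phi_i*(\zeta_i\bar\Pi)-\zeta_i\bar\Pi)\|_{\sobo^{-k,1}}\leq2^{-i}\delta.
$$
Then $\pi'_x=\sum_i\int\phi_i(x-y)\zeta_i(y)\pi_y\dif\lambda(y)$ gives the approximation as $\delta\to0$.

The boundary part of $\Pi$ is a weak-* limit of positive combinations of measures $\delta_x\otimes\pi_x$ with $\D(N_x)\bar\pi_x=0$, so it suffices to treat one of these. Choose coordinates in which $x=0$ and $\Omega$ is locally $\{y_n>\gamma(y')\}$, with $\gamma(0)=0$ and $\nabla\gamma(0)=0$. For small $s>0$ choose $t=t(s)>0$, tending to zero with $s$, such that $|\gamma|\leq ts/2$ for $|y'|\leq s$. On this part of $\Omega$ put
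$$
\rho_s(y)=c\,\zeta(y'/s)\mathbf 1_{\{y_n<ts\}},
$$
and put $\rho_s=0$ elsewhere. Here $\zeta\geq0$ is a fixed bump function in the unit ball, and $c\leq C/(ts^n)$ is such that $\int_\Omega\rho_s=1$. For $i<n$,
$$
\partial_i\rho_s=\partial_n\bigl[cs^{-1}(\partial_i\zeta)(y'/s)\min\{y_n-ts,0\}\bigr]\quad\text{in }\Omega,
$$
and the bracket has $\lebe^1(\Omega)$ norm at most $Ccs^{n-2}(ts)^2\leq Ct$. The homogeneous polynomial $\xi\mapsto\D(\xi)\bar\pi_0$ vanishes on the $\xi_n$-axis, so each of its monomials contains some $\xi_i$ with $i<n$. Hence $\D(\rho_s\bar\pi_0)\to0$ in $\sobo^{-k,1}(\Omega)$, and $\pi'_y=\rho_s(y)\pi_0$ gives the approximation. The claim is proved.

Let $U_j=(z_j,y_j)$ attain $(\Pi,\D\bar\Pi)$. Testing with $|(z,y)-J(x)z|$ shows that $U_j-Jz_j\to0$ in $\lebe^1$. Testing with integrands independent of $y$ shows that $(z_j)$ generates $(\delta_0,\lambda,\nu_x^\infty)$. Together with \eqref{lot}, this gives $\A(a+z_j)\to\A v=T$, and $(a+z_j)$ is the sequence required in (b).

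\emph{{\rm(a)} implies {\rm(b)} for general $\Omega$.} By what we have proved, $(\delta_{a(x)},\lambda\mres\Omega,\nu_x^\infty)$ is generated by some $v_j'$ with $\A v_j'\to T$. Take $\chi_l\in\hold_c^\infty(\Omega,[0,1])$ increasing to $1$ on $\Omega$, with $\chi_l=1$ on the support of $\chi_{l-1}$, and put $v_{j,l}=v_j+\chi_l(v'_j-v_j)$. For fixed $l$, the Leibniz rule and \eqref{lot} give $\A v_{j,l}\to T$. For an integrand $\Phi$ that is Lipschitz in the second variable,
$$
\Bigl|\int_\Omega\Phi(x,v_{j,l})-\int_\Omega\chi_{l-1}\Phi(x,v_j')-\int_\Omega(1-\chi_{l-1})\Phi(x,v_j)\Bigr|\leq C\int_\Omega(1-\chi_{l-1})\chi_l\dif(|v_j|+|v_j'|).
$$
Let $j\to\infty$ and then $l\to\infty$. The right hand side tends to zero. The second and third integrals on the left tend to the interior and the boundary part of the action of $(\delta_{a(x)},\lambda,\nu_x^\infty)$ on $\Phi$. A diagonal sequence gives (b). The converse implication is trivial.
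\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Lp}]
We first work on the torus. Let $\widetilde K$ be a closed convex cone with $\widetilde K\cap\Lambda_\B=\{0\}$. We claim that there are $p_0>1$ and $\tau\geq0$, with $\tau>0$ if $\widetilde K$ contains no line, such that for $1<p<p_0$, $0\leq E\in\lebe^p(\T)$ and every $\B$-free measure $U$,
\begin{equation}\label{torus}
\dist(U,\widetilde K)\leq E+\tau|U|\quad\Longrightarrow\quad\|U\|_{\lebe^p}\leq C\bigl(\|E\|_{\lebe^p}+|U|(\T)\bigr).
\end{equation}

If $\widetilde K$ contains no line, there is a linear form $\ell$ with $\ell\geq3|\cdot|$ on $\widetilde K$. For large $t$, the function $H=t\dist(\cdot,\widetilde K)-\ell$ is a barrier for $\Lambda_\B$, and $H+|\cdot|\leq M\dist(\cdot,\widetilde K)-2|\cdot|$ with $M=t+3+|\ell|$. Put $\tau=1/M$, so that $H(U)+|U|\leq ME-|U|$. Lemma \ref{key} with $\eps=1$ and $p=1+\eta$ gives, for $m=|U|(\T)$,
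$$
\int_{\T}b(|U|)|U|\leq\int_{\T}b(|U|)ME\dif x+Cb(m)m\leq\frac12\int_{\T}b(|U|)|U|+\int_{\T}b(2ME)ME\dif x+Cb(m)m.
$$
All terms are finite, so the first one on the right can be absorbed. Multiply by $R^\eta$ and let $R\to\infty$. Since $R^\eta b(s)\nearrow s^\eta$, while $b=1$ on the singular part, the singular part vanishes and \eqref{torus} holds.

For a general cone put $\tau=0$, $Z=\widetilde K\cap(-\widetilde K)$ and $K'=\widetilde K\cap Z^\perp$. Then $K'$ contains no line and $\widetilde K=Z+K'$. The map $S=S(\xi)=\B(\xi)|_Z$ is injective for $\xi\neq0$, and
$$
\B'(\xi)=\det(S^{\mathsf T}S)\bigl(\mathrm{Id}-S(S^{\mathsf T}S)^{-1}S^{\mathsf T}\bigr)\B(\xi)|_{Z^\perp}
$$
is a homogeneous polynomial symbol with kernel $Z^\perp\cap(Z+\ker\B(\xi))$. Hence $K'\cap\Lambda_{\B'}=\{0\}$. The component $U'$ of $U$ in $Z^\perp$ is $\B'$-free and satisfies $\dist(U',K')=\dist(U,\widetilde K)$, so the previous case bounds $U'$ in $\lebe^p$. The nonzero Fourier coefficients of $U-U'$ are $-(S^{\mathsf T}S)^{-1}S^{\mathsf T}\B(\xi)\widehat{U'}(\xi)$, and Mikhlin's theorem completes the proof of \eqref{torus}.

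Now fix $x_0\in\overline\Omega$ and apply the claim to $\B=\D$ and $\widetilde K=J(x_0)K$. Under either hypothesis of the theorem there is a ball $B$ about $x_0$, of radius less than $\frac12$, such that $|J-J(x_0)|\leq\tau$ on $B\cap\Omega$. Let $p<\frac n{n-1}$ and $\varphi\in\hold_c^\infty(B\cap\Omega,[0,1])$, and take $U=\varphi Jv-e$ from Lemma \ref{local}. Then $\varphi|v|\leq|U|$ and
$$
\dist(U,\widetilde K)\leq C\varphi\dist(v,K)+|e|+\tau|U|,
$$
so \eqref{torus} gives the required bound for $\varphi v$. Finitely many such balls cover $\overline\Omega$, and a partition of unity on $\omega$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exact}]
Put $a(x)=\bar\nu_x$. Truncating at slowly increasing heights, we write $v_j=o_j+c_j$, where $o_j\rightharpoonup a$ in $\lebe^1$, and $c_j$ generates $(\delta_0,\lambda,\nu_x^\infty)$ and is carried by a Borel set $E_j$ with $\Ln(E_j)\to0$. For $r\leq1$, let $h_1,\dots,h_m$ be independent random vectors with the uniform density $\phi_r$ on $B_r(0)$, and put $\sigma=\frac1m\sum\delta_{h_i}$. Splitting $o_j$ at height $M$ and computing a variance, we get
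$$
\mathbb E\|\sigma*o_j-\phi_r*o_j\|_{\lebe^1}\leq\frac{CM}{\sqrt m}+2\int_{\{|o_j|>M\}}|o_j|\dif x.
$$
By uniform integrability, the left hand side tends to zero as $m\to\infty$, uniformly in $j$ and $r$. Fubini's theorem gives
$$
\mathbb E\sum_{i\neq l}|c_j|(E_j+h_l-h_i)\leq m^2|c_j|(\Omega)\frac{\Ln(E_j)}{\Ln(B_r)}.
$$
Also $\phi_r*o_j\to\phi_r*a$ in $\lebe^1$ for fixed $r$. We can therefore choose $m_j\to\infty$ and $r_j\to0$ slowly, and then realizations $\sigma_j$, so that $\sigma_j*o_j\to a$ in $\lebe^1$, $m_j\Ln(E_j)\to0$, and the sum over $i\neq l$ tends to zero.

Then $\sigma_j*c_j$ is carried by sets of vanishing measure. After a change that vanishes in total variation, its $m_j$ summands are mutually singular. So, for continuous $\Phi$ that are Lipschitz and positively $1$-homogeneous in the second variable,
$$
\int_{\R^n}\Phi(x,\sigma_j*c_j)=\frac1{m_j}\sum_i\int_\Omega\Phi(x+h_i,c_j)+o(1)\to\int_\Omega\langle\nu_x^\infty,\Phi(x,\cdot)\rangle\dif\lambda.
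$$
As $\lambda(\partial\Omega)=0$, no mass is lost outside $\Omega$. Thus $(\sigma_j*c_j)$ generates $(\delta_0,\lambda,\nu_x^\infty)$, and adding $\sigma_j*o_j$ gives the result.
\end{proof}

\begin{remark}\label{rem:exact}
Suppose that $\A$ is homogeneous with constant coefficients, constant rank and spanning wave cone, and that $T=0$ and $\lambda(\partial\Omega)=0$. By Lemma \ref{dual}(b), condition (c) implies \eqref{jensen} for $\nu_x=\delta_{a(x)}$. So the sequence in (b) can be taken of the form $\phi_j*v+\psi_j$ given by \cite{KrRa}. For $\A=\operatorname{curl}$ this is the theorem of \cite{KR}. For the second order Saint-Venant operator it shows that the interior concentration-angle measures of symmetric gradients are precisely the superpositions of probability measures with barycentres of the form $\zeta\odot\xi$.
\end{remark}

\begin{remark}
Lemma \ref{key} also gives a rate. By the \L ojasiewicz inequality, $\kappa$ in \eqref{eta} can be taken to be a constant times a power of $\eps$. Hence $\eta_0\geq c\eps^q$ for all $1$-Lipschitz barriers $H$, with $c,q>0$ depending only on $n$ and $\B$. Let $U$ be a $\B$-free measure on $\T$ of unit mass, carried by a set of Lebesgue measure at most $\delta\leq\frac14$. Take $\eta=\eta_0$ and $R=\delta^{-1/2}$. Then $b(1)\leq\delta^{\eta/2}$, and H\"older's inequality gives $\int(1-b(|U|))|U|\leq\delta^{\eta/2}$. Thus \eqref{keyineq} yields $\int H(U)\geq-\eps-2\delta^{\eta/2}$, and choosing $\eps=|\log\delta|^{-1/(q+1)}$ we get
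$$
\int_{\T}H(U)\geq-C|\log\delta|^{-1/(q+1)}.
$$
We do not know whether the logarithm is necessary.
\end{remark}

\begin{example}\label{ex}
Let $\Omega=(0,1)^2$. We show that two features of Theorem \ref{thm} cannot be avoided.

First, the constraint in (b) cannot always be imposed exactly. Let $\A v=(\partial_1v^1,\partial_2v^2)$, which does not have constant rank, and let $z=(1,1)/\sqrt2$. The Young measure $(\delta_0,\mathscr L^2,\frac12(\delta_z+\delta_{-z}))$ satisfies (c) with $T=0$, and any generating sequence has $\int_\Omega\min\{|v_j^1|,|v_j^2|\}\to1/\sqrt2$. But exact solutions have the form $(v^1(x_2),v^2(x_1))$. If they are bounded in $\lebe^1$ and tend to zero in measure, then
$$
\int_\Omega\min\{|v_j^1|,|v_j^2|\}\dif x\leq\int_0^1|v_j^1|^{1/2}\dif x_2\int_0^1|v_j^2|^{1/2}\dif x_1\to0.
$$

Second, the description of boundary concentrations fails in Lipschitz domains. In a $\hold^1$ domain, \eqref{bdry} implies that $\nu_x^\infty\in\CC(\Lambda_x)$ on the boundary too. On the square, take $\A=\operatorname{curl}$, $u(x)=((1-x_1-x_2)_+,(1-x_1-2x_2)_+)$ and $u_j(x)=ju(jx)$. The gradients $Du_j$ concentrate at the corner $0$, and $\nu_0^\infty$ consists of two atoms, in the directions of
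$$
Z_1=-\begin{pmatrix}1&1\\1&2\end{pmatrix}\quad\text{and}\quad Z_2=-\begin{pmatrix}1&1\\0&0\end{pmatrix}.
$$
Since $\det(sZ_1+tZ_2)=s(s+t)$, a positive measure on these two directions whose barycentre has rank at most one cannot charge the first. Hence $\nu_0^\infty\notin\CC(\Lambda_0)$.
\end{example}

\end{document}
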